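\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nil}{Nil}
\newcommand{\KH}{K\!H}
\newcommand{\COP}{\mathcal{C}\mathrm{op}}
\newcommand{\IE}{\mathbb{E}}\newcommand{\IN}{\mathbb{N}}\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQ}{\mathbb{Q}}\newcommand{\IR}{\mathbb{R}}\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\cala}{\mathcal{A}}\newcommand{\calc}{\mathcal{C}}\newcommand{\cald}{\mathcal{D}}
\newcommand{\cale}{\mathcal{E}}\newcommand{\calh}{\mathcal{H}}\newcommand{\calp}{\mathcal{P}}
\newcommand{\calr}{\mathcal{R}}\newcommand{\calx}{\mathcal{X}}\newcommand{\caly}{\mathcal{Y}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
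\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\title{On the homotopy $K$-theory of Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hecke algebras, homotopy $K$-theory, Farrell-Jones Conjecture}

\begin{document}

\begin{abstract}
We prove the Farrell-Jones Conjecture for the homotopy $K$-theory of the Hecke algebra of every totally disconnected group, with coefficients in any ring containing $\IQ$. For regular coefficients it follows that the assembly map in algebraic $K$-theory is always split injective and that its cokernel is a rational vector space. In particular it is bijective with finite coefficients.
\end{abstract}

\maketitle

\section{Introduction}

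Let $G$ be a td-group and $R$ a unital ring containing $\IQ$. For regular $R$, the $K$-theoretic Farrell-Jones Conjecture for the Hecke algebra $\calh(G;R)$ asserts that the assembly map for the family of compact open subgroups
\begin{equation}\label{ass}
H_n^G(E_{\COP}(G);\mathbf{K})\to K_n(\calh(G;R))
\end{equation}
is bijective for all $n\in\IZ$.

Bartels and L\"uck~\cite{BL} proved this when $G$ is an extension of $\IZ$ by a compact group, where it takes the form of a Wang sequence. They later proved it for closed subgroups of reductive $p$-adic groups and uniformly regular $R$~\cite{BLred}, and L\"uck~\cite{Lueck} treated the same groups in prime characteristic. These proofs rest on an action of $G$ on a line or a building. In the introduction of~\cite{BLred} it is asked whether split injectivity of~\eqref{ass} can be obtained for further classes of td-groups.

We make no assumption on the group. Let $\KH$ be Weibel's homotopy $K$-theory~\cite{WeibelKH}.

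\begin{theorem}\label{main}
For every td-group $G$ and every unital ring $R$ containing $\IQ$, the assembly map
\[
H_n^G(E_{\COP}(G);\mathbf{KH})\to \KH_n(\calh(G;R))
\]
is bijective for all $n\in\IZ$.
\end{theorem}

\begin{corollary}\label{cor}
Let $G$ be any td-group and $R$ a regular ring containing $\IQ$. Then:
\begin{enumerate}[(i)]
\item The map~\eqref{ass} is split injective, and
\[
K_n(\calh(G;R))\cong H_n^G(E_{\COP}(G);\mathbf{K})\oplus \Nil_n,
\]
where $\Nil_n=\ker(K_n\to\KH_n)$ is a $\IQ$-vector space;
\item The map~\eqref{ass} is bijective on torsion subgroups, and it is bijective with $\IZ/m$-coefficients for every $m\ge1$;
\item The map~\eqref{ass} is bijective if and only if $K_n(\calh(G;R))\to\KH_n(\calh(G;R))$ is.
\end{enumerate}
\end{corollary}

Both results hold for the twisted Hecke algebras $\calh(G;R,\rho,\omega)$ of~\cite{BL}, see Section~\ref{sec:hecke}. Regular algebras have $K=\KH$, so by~(iii) regularity of the Hecke algebra alone now implies the conjecture. We do not prove that $\Nil_n$ vanishes in general. This is the only part of the bijectivity of~\eqref{ass} that is left open. For discrete $G$, Theorem~\ref{main} is the $\KH$-Isomorphism Conjecture of~\cite{BLKH} for $\IQ$-algebras.

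As in~\cite{FJ,BLR}, we transfer a $K$-theory class to a flow space. For lack of geodesics we use all paths of bounded speed in a graph on which $G$ acts. This space is infinite-dimensional, and we do not construct covers of bounded dimension. Instead we prove a linear estimate, see Section~\ref{sec:cost}. It allows covers by $o(L)$ sets, provided that each set carries a circle-valued function, a \emph{clock}, which keeps running for time $L$. Such clocks are chosen at random in Section~\ref{sec:random}. The input is a function of the path which varies along the flow but can be recovered from one sample per unit of time. Its existence, proved in Section~\ref{sec:predict}, is the point where the compact subgroups of a non-discrete group cause the main difficulty.

Several tools are borrowed. The use of Rees algebras goes back to Quillen~\cite{Quillen}, and the periodic resolution in Lemma~\ref{algebra} is that of Shamash and Eisenbud~\cite{Eisenbud}. Trading entropy against dimension is an idea of Lindenstrauss and Weiss~\cite{LW}. Section~\ref{sec:random} uses a weighted form of Broder's sampling method~\cite{Broder} and the argument behind Bulinskaya's lemma on double zeros of random functions.

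\subsection{Conventions and notations}
\begin{itemize}
\item td-groups are Hausdorff, second countable, locally compact and totally disconnected;
\item An action on a set is \emph{smooth} if its stabilizers are open, and \emph{proper} if they are compact and open;
\item dg categories are small and $\IQ$-linear. Stable $\infty$-categories, including quotients and tensor products, are idempotent completed;
\item $\KH$ is a Morita invariant of dg categories which commutes with filtered colimits, sends localization sequences to cofiber sequences, and inverts $\calc\to\calc\otimes\IQ[u]$, see~\cite{Tabuada};
\item $\IP$ and $\IE$ denote probability and expectation.
\end{itemize}

\section{Hecke algebras and dg categories}\label{sec:hecke}

We use the setup of~\cite[Section~2]{BL}. Thus $N\subseteq G$ is a closed normal subgroup with quotient $Q$, $\rho$ is an action of $G$ on $R$ with open kernel, and $\omega$ is a compatible normal character of $N$. In this generality the source of the assembly map is the $Q$-homology of $E_{\COP}(Q)$. In Corollary~\ref{cor} we assume, as in~\cite{BL}, that $N$ is locally central. Non-degenerate $\calh(G;R,\rho,\omega)$-modules are the same as \emph{representations}, by which we mean $R$-modules with a smooth semilinear $G$-action on which $N$ acts through $\omega^{-1}$.

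A \emph{$Q$-category} is a dg category $\calc$ with a $Q$-action which is smooth on objects and on morphisms. Define a dg category $\cala[\calc]$ as follows. An object consists of a proper $Q$-set $A$ with finitely many orbits, a $Q$-map $\pi\colon A\to\ob\calc$, and a representation $M=\bigoplus_{a\in A}M_a$ with $gM_a=M_{ga}$ and each $M_a$ finitely generated projective over $R$. Morphisms are the $Q$-invariant matrices with entries in $\Hom_R(M_a,M'_b)\otimes\calc(\pi a,\pi'b)$ which are supported on finitely many orbits.

We regard smooth $Q$-sets as discrete $Q$-categories. Then $\cala[Q/H]$ is Morita equivalent to the Hecke algebra of the preimage of $H$, and this functor on the smooth orbit category defines the assembly map, compare~\cite[Section~6]{BLinh}. Let $\Sigma$ be the disjoint union of the $Q/U$ for $U$ compact open. The realization of $\Sigma^{\bullet+1}$ is a model for $E_{\COP}(Q)$. Put
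\[
\Wh(\calc)=\operatorname{cofib}\bigl(|\KH(\cala[\calc\otimes\Sigma^{\bullet+1}])|\to\KH(\cala[\calc])\bigr).
\]
We use the same notation for any augmented simplicial stable category. Theorem~\ref{main} says $\Wh(\mathrm{pt})\simeq0$.

\begin{lemma}\label{formal}
\begin{enumerate}[(i)]
\item $\cala[-]$ preserves Morita equivalences. A smooth equivariant $\calc$-$\calc'$-bimodule which is perfect over $\calc'$ induces a functor $\Perf\cala[\calc\otimes Z]\to\Perf\cala[\calc'\otimes Z]$, naturally in the $Q$-set $Z$;
\item $\cala[-]$ sends a full invariant subcategory and its Drinfeld quotient~\cite{Drinfeld} to a localization sequence;
\item Call $\calc$ \emph{block diagonal} if there is a $Q$-map from $\ob\calc$ to a proper $Q$-set with no non-zero morphisms between different fibers. In this case $\calc\otimes\Sigma^{\bullet+1}\to\calc$ has an extra degeneracy.
\end{enumerate}
\end{lemma}
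\begin{proof}
Since $\IQ\subseteq R$, invariants under compact groups are exact. Hence $\cala[\calc]$-modules are smooth equivariant $\calc$-modules with coefficients in $R$, on which $N$ acts through $\omega^{-1}$. The modules induced from representable ones over arbitrarily small compact open subgroups are compact generators. Derived tensor products are computed by bar constructions, so they commute with forgetting the action. A finite cell module with a map to a smooth module is fixed by an open subgroup, so perfect bimodules preserve compact objects. This gives~(i).

A representable module of the Drinfeld quotient is acyclic on the subcategory. It differs from the representable $\calc$-module by a bar construction on that subcategory. This gives~(ii). For~(iii), map the proper $Q$-set to $\Sigma$.
\end{proof}

\section{Filtered categories and their cost}\label{sec:cost}

\subsection{The definition of cost}

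A \emph{filtered category} $\calr$ is a $Q$-category with two additional invariant structures. The first is an exhaustive increasing filtration by subcomplexes $\calr_\ell(x,y)$, $\ell\in[0,\infty)$, which is additive under composition and has the identities in $\calr_0$. The second is a function $d\colon\ob\calr\times\ob\calr\to\IN\cup\{\infty\}$, not necessarily symmetric, which vanishes on the diagonal and satisfies the triangle inequality, such that $\calr_\ell(x,y)=0$ for $\ell<d(x,y)$.

Let $S=\IQ[t^a\mid a\in\IR_{\ge0}]$, graded by the weight $a$. Write $M(n)$ for the shift of a graded module, so that a map $M(n)\to M'(n')$ has weight $n'-n$. The Rees category $\bigoplus_\ell\calr_\ell$ is $S$-linear and flat over $S$, and Lemma~\ref{formal} applies to it. Let $\calx(\calr)$ be the augmented simplicial category of perfect graded modules over the Rees categories of $\cala[\calr\otimes\Sigma^{\bullet+1}]$. Tensor products of stable categories are taken over $\Perf(S)$, the perfect graded $S$-modules.

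Put $\Lambda_s=S/t^s$. Let $\cale_s$ be the thick subcategory of the derived category of graded $\Lambda_s$-modules generated by the $\Lambda_a(n)$ with $a\le s$. The colimit $\cale_\infty$ along the restriction functors is the category of perfect torsion $S$-modules. Put
\[
W_s(\calr)=\pi_*\Wh(\calx(\calr)\otimes\cale_s).
\]
Inverting $t$ forgets the filtration. So localization gives a boundary map
\begin{equation}\label{boundary}
\partial\colon\pi_{*+1}\Wh(\calr)\to W_\infty(\calr)=\colim_sW_s(\calr).
\end{equation}
The weights give a semi-orthogonal decomposition of $\calx(\calr)$, so $\Wh(\calx(\calr))$ is a sum of copies of $\Wh(\calr_0)$. Hence $\partial$ is bijective if $\calr_0$ is block diagonal.

\begin{definition}
Fix $r>0$. Let $\cost(\calr)$ be the infimum of the $c>0$ such that $W_s(\calr)\to W_{s+c}(\calr)$ is zero whenever $r\le s\le s+c\le2r$. Put $c_r=80r^2$.
\end{definition}

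\begin{theorem}\label{cost}
\begin{enumerate}[(i)]
\item A block diagonal filtered category has cost zero;
\item If $\calr'$ is a full invariant subcategory, then $\cost\calr\le\cost\calr'+\cost(\calr/\calr')$;
\item If a filtered $Q$-functor $\calr'\to\calr$ is bijective on objects and on morphisms in every filtration degree $\ell\le L$, then $\cost\calr\le\cost\calr'+c_r/L$;
\item Let $\calr$ have an additional invariant $\IZ$-grading. Let $\calr^{(n)}$ have objects $\ob\calr\times\IZ/n$, the morphisms $(x,i)\to(y,j)$ being those of degree congruent to $j-i$. Then $\cost\calr\le\max(\cost\calr^{(n)},\cost\calr^{(n+2)})$ for odd $n$.
\end{enumerate}
\end{theorem}

Here $\calr/\calr'$ is the Drinfeld quotient, with the contractions in filtration zero, restricted to the objects outside $\calr'$. It keeps the function $d$.

\subsection{Factoring the restriction functor}

\begin{lemma}\label{algebra}
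Let $r\le s<s+2\delta\le2r$ and $w=10r^2/\delta$. The functor $\cale_s\to\cale_{s+2\delta}$ factors $S$-linearly as $\cale_s\xrightarrow{F}\cale\to\cale_{s+2\delta}$, where:
\begin{enumerate}[(a)]
\item $\cale$ is generated by the shifts of objects $\Lambda_a$, $a\le s+\delta$, whose graded morphism complexes are acyclic in weights below $-w$;
\item $F$ is a retract of a composite $\cale_s\xrightarrow{P}\Perf(\Lambda_s)\xrightarrow{F}\cale$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $s_j=s+j\delta$ and $m=\lceil4r/\delta\rceil$. Let $A_{s,m}$ be the free $S$-algebra on generators $h_j$, $1\le j\le m$, of cohomological degree $1-2j$ and weight $js$. Its differential is defined by $dH+H^2\equiv t^su$ modulo $u^{m+1}$, where $H=\sum h_ju^j$ and $u$ is central. The map $A_{s,\infty}\to\Lambda_s$ is a quasi-isomorphism. Indeed, it factors through the Koszul algebra $S[\xi]$, $d\xi=t^s$, and filtering by the sum of the indices gives the standard free resolution of an exterior algebra.

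Put $A=A_{s_1,m}$, and let $\cale$ be generated by the $A$-modules $\Lambda_a(n)$. Since $A$ is free on generators of weight at most $2rm$, and $\Lambda_a$ has an $S$-resolution with generators of weight at most $2r$, the weights in~(a) are at least $-2r(m+1)\ge-w$.

To obtain $\cale\to\cale_{s_2}$ we need an $S$-algebra map $A_{s_2,\infty}\to A$. This is a homogeneous series $H\in uA[[u]]$ for which $\Omega=dH+H^2-t^{s_2}u$ vanishes. Start with $H=\sum_{j\le m}t^{j\delta}h_ju^j$. As $m\delta\ge2s_2$, we have $\Omega\in t^{2s_2}u^kA[[u]]$ with $k=2$. The operator $D=d+[H,-]$ satisfies $D\Omega=0$ and $D(\partial_uH)=t^{s_2}+\partial_u\Omega$. So adding $X=-t^{-s_2}(\partial_uH)\Omega$ to $H$ replaces $\Omega$ by
\[
X^2-t^{-s_2}(\partial_u\Omega)\Omega\in t^{2s_2}u^{2k-1}A[[u]].
\]
The iteration converges $u$-adically. The composite $A_{s_2,\infty}\to A\to\Lambda_{s_1}$ is the standard map for degree reasons.

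For~(b), write $\Lambda_s\otimes^{\mathbf L}_S\Lambda_s=\Lambda_s[\xi]$. The diagonal bimodule has the free resolution with basis $e_j$, $j\ge0$, and $de_j=\xi e_{j-1}$. Let $P$ be given by the subcomplex $j<m$. It takes values in $\Perf(\Lambda_s)$, because the objects of $\cale_s$ are perfect over $S$. Over $\Lambda_{s_1}\otimes^{\mathbf L}_S\Lambda_s=\Lambda_s[\xi']$, where $\xi'\mapsto t^\delta\xi$, there is the analogous resolution with basis $e_j'$. The comparison map is $e_j'\mapsto t^{j\delta}e_j$, which vanishes for $j\ge m$. Thus $P\to\mathrm{id}$ has a section after restriction to $\Lambda_{s_1}$, and hence to $A$.
\end{proof}

\subsection{Proof of Theorem~\ref{cost}}

Assertions (i) and (ii) follow from Lemma~\ref{formal} and the long exact sequence.

(iii) Put $\delta=40r^2/L$, so that $L=4w$. Regard $\calx=(\calx(\calr')\to\calx(\calr))$ as a single diagram. For diagrams of this shape let $\Theta$ be the cofiber of the induced map on $\Wh$. All functors below are maps of such diagrams. It suffices to show that $F\colon\cald=\calx\otimes\cale_s\to\caly=\calx\otimes\cale$ is zero on $\pi_*\Theta$.

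For $I\subseteq\IR$ let $\caly_I$ be generated by the $x\otimes\Lambda_a(n)$ with $x$ representable and $n\in I$. If $I$ has length at most $3w$, then by~(a) the morphisms between these objects only involve filtration degrees at most $L$. Therefore $\Theta(\caly_I)\simeq0$ and $\Theta(\caly/\caly_I)\simeq\Theta(\caly)$.

The weights give a semi-orthogonal decomposition of $\calx\otimes\Perf(\Lambda_s)$. Hence $T=FP$ sits in cofiber sequences $T_{>c}\to T\to T_{\le c}$ whose outer terms take values in $\caly_{(c,\infty)}$ and $\caly_{(-\infty,c]}$. By~(b), $F$ is the image of a homotopy idempotent $e$ of $T$. By~(a), the mapping spectrum from $T_{>c+w}$ to $T_{\le c}$ is zero. So $e$ lifts uniquely to $e_c\colon T_{>c+w}\to T_{>c}$. By the same uniqueness,
\[
e_ce_{c+w}\simeq e_c\iota\simeq\iota e_{c+w},
\]
where $\iota$ denotes the inclusions. Modulo $\caly_{[c,c+2w]}$ these inclusions are equivalences, and $e_c$ is a homotopy idempotent. Homotopy idempotents split in an idempotent complete stable category. The image of $e_c$ is a functor $\cald\to\caly/\caly_{[c,c+2w]}$, which induces $\phi_c\colon\pi_*\Theta(\cald)\to\pi_*\Theta(\caly)$. The functors for $c$ and $c+w$ agree modulo $\caly_{[c,c+3w]}$, so $\phi_c=\phi_{c+w}$.

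Any $x\in\pi_*\Theta(\cald)$ comes from the subcategory generated in a bounded range of shifts. On this subcategory $T_{>c}\simeq T$ for $c\ll0$ and $T_{>c}\simeq0$ for $c\gg0$. Hence $F(x)=0$.

(iv) The composite $\calr\to\calr^{(n)}_\oplus\to\calr_\oplus$ of $x\mapsto\bigoplus_i(x,i)$ with the projection sends a morphism $f$ of degree $j$ to $f\otimes\sigma^j$, where $\sigma$ is the cyclic permutation matrix. For odd $n$ it is a product of elementary matrices, so it is joined to $1$ by an element of $\mathrm{SL}_n(\IZ[u])$. By homotopy invariance the composite induces multiplication by $n$ on each $W_s$. Now use that $n$ and $n+2$ are coprime. \qed

\begin{lemma}\label{anchor}
Let $V$ be a proper $Q$-set and $x\mapsto f_x$ a $Q$-map $\ob\calr\to[0,1]^V$. Suppose that each $f_x$ has maximum $1$ and at most $q$ non-zero entries, and that $\|f_x-f_y\|_\infty<1/2q$ if $d(x,y)\le L$. Then $\cost\calr\le qc_r/L$.
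\end{lemma}
\begin{proof}
Let $j(x)\le q$ be minimal such that the $j$-th and $(j+1)$-st largest entries of $f_x$ differ by at least $1/q$. Let $A(x)\subseteq V$ carry the $j(x)$ largest entries. If $j(x)=j(y)$ and $d(x,y)\le L$, then $A(x)=A(y)$. Filter $\calr$ by the value of $j$. Each subquotient agrees up to filtration $L$ with its block diagonal part for $A$. Apply Theorem~\ref{cost}.
\end{proof}

\section{The space of paths}\label{sec:paths}

Both sides of the assembly map commute with directed unions of open subgroups. So we assume from now on that $Q$ is compactly generated. Then $Q$ acts properly and transitively on the vertex set $V$ of a connected locally finite graph. Let $d_V$ be its metric and $x_0$ a vertex with stabilizer $U$.

For $\kappa\in\IN$ let $\widetilde Y$ be the set of right continuous step functions $\gamma\colon\IR\to V$ which satisfy $d_V(\gamma(s),\gamma(t))\le\kappa(t-s+1)$ and have at most $\kappa(t-s+1)$ jumps in $(s,t)$, for all $s<t$. It carries the metric $\dist(\gamma,\gamma')=\int_{\gamma(t)\ne\gamma'(t)}e^{-|t|}dt$ and the flow $\Phi_t\gamma=\gamma(\cdot+t)$. The quotient $Y=Q\backslash\widetilde Y$ is compact and metrizable.

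\begin{definition}
A \emph{model} over a closed set $F\subseteq Y$ is a sequence of filtered categories $\calr^i$ with $Q$-maps $x\mapsto\gamma_x$ from $\ob\calr^i$ to the preimage of $F$ such that for every $\ell$
\[
\lim_{i\to\infty}\ \sup_{d(x,y)\le\ell}\ \min_{|\tau|\le\ell}\dist(\Phi_\tau\gamma_x,\gamma_y)=0.
\]
Let $\cost(F)$ be the supremum of $\limsup_i\cost\calr^i$ over all models.
\end{definition}

Theorem~\ref{cost}~(ii) gives $\cost(F\cup F')\le\cost F+\cost F'$.

\begin{lemma}[Transfer]\label{transfer}
If $\cost Y=0$ for all $\kappa$ and $r$, then $\Wh(\mathrm{pt})\simeq0$.
\end{lemma}
\begin{proof}
Consider the topological category with objects $V$ whose morphisms $v\to v'$ are step functions $[0,\tau)\to V$, thought of as running from $v'$ to $v$. Composition is concatenation, and convergence means convergence of $\tau$ and convergence in measure. Let $\mathbf P^k$ be the subcategory generated by two kinds of morphisms. A \emph{pause} is a constant function with value $v=v'$. An \emph{elementary} morphism has $1\le\tau\le k$ and at most $k$ jumps, and its values and $v'$ lie within distance $k$ of $v$. Let $\calp^k_\ell(v,v')$ be the normalized rational singular chains on the space of morphisms with $\tau\le\lfloor\ell\rfloor$. This defines a filtered category.

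Each of these spaces becomes null-homotopic for larger $k$ and $\ell$: add a pause of length one, overwrite the function gradually by a constant, and shrink $\tau$ to $1$. So $\colim_k\calp^k\to\mathrm{pt}$ is a quasi-equivalence. A given $\alpha\in\pi_*\Wh(\mathrm{pt})$ therefore lifts to $\alpha'\in\pi_*\Wh(\calp^k)$ for some $k$, and $\partial\alpha'$ comes from $W_r(\calp^k)$ for some $r$.

Fix $i\ge1$. Let $X(v)$ be the space of restrictions to $[0,4i)$ of morphisms of $\mathbf P^k$ with target $v$ and $\tau\ge4i$. The category $\mathbf P^k$ acts on these spaces by concatenating and restricting. The action of pauses contracts $X(v)$. The elements of $X(v)$ have values in a finite set and boundedly many jumps. So finitely many moments $\int_{\xi(t)=p}t^jdt$ embed $X(v)$ as a compact semialgebraic set, on which $Q_v$ acts through a finite group. Choose, equivariantly in $v$, finite covers by open semialgebraic sets, any two elements of which differ on a set of measure at most $i^{-2}$. Let $O_\xi$ be the intersection of the members containing $\xi$.

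On $\coprod_vX(v)$ allow two moves. Passing from $\xi$ to a point of $O_\xi$ has length $0$, and applying a morphism has length $\lceil\tau\rceil$. Let $d(\xi,\xi')$ be the least total length needed to get from $\xi$ to $\xi'$. It is finite, as the graph is connected. Put $\calr^i_\ell(\xi,\xi')=\IQ$ for $\ell\ge d(\xi,\xi')$ and $0$ otherwise. Without its filtration $\calr^i$ is equivalent to $\mathrm{pt}$, and $\calr^i_0$ is block diagonal. Extend $\xi$ to $\IR$ by reflections and put $\gamma_\xi=\xi(\cdot+2i)$. This lies in $\widetilde Y$ for a $\kappa$ depending only on $k$. If $d(\xi,\xi')\le\ell\le i$, then for some $\tau\in[0,\ell]$ we have $\xi'=\xi(\cdot-\tau)$ on $[i,4i)$ outside a set of measure $(\ell+1)i^{-2}$. So the $\calr^i$ form a model over $Y$.

Define a filtered $\calp^k$-$\calr^i$-bimodule by
\[
T_v(\xi)_\ell=C_*\bigl(\{\xi'\in X(v)\mid d(\xi,\xi')\le\ell\}\bigr).
\]
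We claim that its Rees module is perfect over $\calr^i$. Choose a finite filtration of $X(v)$ by unions $X_j$ of sets $O_\xi$ such that $X_j\setminus X_{j-1}=\{\xi\mid O_\xi=O_{\xi_j}\}$. By excision, the corresponding subquotient of $T_v$ is quasi-isomorphic to $\calr^i(-,\xi_j)\otimes C_*(O_{\xi_j},O_{\xi_j}\cap X_{j-1})$. Semialgebraic pairs have finite-dimensional homology, which proves the claim.

Without filtrations $T_v=C_*(X(v))\simeq\IQ$, so $T$ sends $\alpha'$ to $\alpha\in\pi_*\Wh(\calr^i)$. Hence $\partial\alpha$ comes from $W_r(\calr^i)$. For large $i$ we have $\cost\calr^i<r$, so $\partial\alpha=0$. By~\eqref{boundary}, $\alpha=0$.
\end{proof}

\section{Clocks}\label{sec:clocks}

Fix $\kappa$ and $r$. Let $o_T(\gamma,p)$ be the proportion of $[0,T]$ which $\gamma$ spends at $p$, and $o_T(\gamma)=\max_po_T(\gamma,p)$.

\begin{lemma}\label{recurrent}
We have $\cost\{o_T\ge1/j\}\le18j^3c_r/T$.
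\end{lemma}
\begin{proof}
Apply Lemma~\ref{anchor} with $q=2j$, $L=T/9j^2$, and $f_x(p)$ the truncation of $2j\,o_T(\gamma_x,p)-1$ to $[0,1]$.
\end{proof}

\begin{definition}
A \emph{clock} on an open set $\Omega\subseteq Y$ is a continuous map $z\colon\Omega\to\IR/\IZ$ with the following property. For every compact $\Omega'\subseteq\Omega$ and every $B$, the orbit segments in $\Omega'$ on which a continuous lift of $z$ has oscillation at most $B$ have bounded duration.
\end{definition}

\begin{lemma}\label{clock}
If $\Omega$ carries a clock and $F$ is closed with $\Phi_{[-L,L]}F\subseteq\Omega$, then $\cost F\le3c_r/L$.
\end{lemma}
\begin{proof}
A path in $\widetilde Y$ with a period in $(0,3L]$ takes boundedly many values. So it satisfies $o_T\ge2/j$ for a fixed $j$ and all $T$. By Lemma~\ref{recurrent} with $T\to\infty$, we may assume that no such path lies over $F$.

Consider a model over $F$ and let $i$ be large. For $d(x,y)\le L$ choose $|\tau(x,y)|\le L$ with $\dist(\Phi_{\tau(x,y)}\gamma_x,\gamma_y)=o(1)$. By compactness and the absence of short periods, $\tau$ is unique up to $o(1)$. For the same reason it is additive up to $o(1)$ on triples where all three values are defined. Let $\theta(x,y)\in\IR$ be the lift of $z(\gamma_y)-z(\gamma_x)$ closest to the increment of $z$ from $\gamma_x$ to $\Phi_{\tau(x,y)}\gamma_x$ along the flow. Then $\theta$ is invariant, exactly additive on those triples, and bounded by some $B$ independent of $i$. Lifting $z$ to $[0,1)$ and subtracting its coboundary turns $\theta$ into an integer, the degree of $(x,y)$.

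Let $\calr'_\ell(x,y)$ have one summand $\calr^i_\ell(x,y)$ for each integer which is the total degree of a chain from $x$ to $y$ with steps of $d$-length at most $L$ and total length at most $\ell$. For $\ell\le L$ additivity gives $\calr'_\ell=\calr^i_\ell$. By Theorem~\ref{cost}~(iii) and~(iv) it suffices to show $\limsup_i\cost\calr'^{(n)}\le2c_r/L$ for $n>4B$. Here $d$ on $\calr'^{(n)}$ is the least length of a chain with the right degree modulo $n$.

An object of $\calr'^{(n)}$ has a phase in $\IR/n\IZ$ lifting $z$, which changes by $\theta$ along a step of length at most $L$. Divide the objects according to the two half circles. By Theorem~\ref{cost}~(ii) it suffices to bound the cost of each of the two subquotients by $c_r/L+o(1)$.

Fix $m$ and consider a chain of at most $m$ steps in one half, each of length at most $L$ in one of the two directions. For large $i$ it follows an orbit segment in a fixed compact neighborhood $\Omega'\subseteq\Omega$ of $\Phi_{[-L,L]}F$. The lift of $z$ has oscillation at most $2n+B'$ on this segment, where $B'$ bounds the oscillation on segments of duration $L$ in $\Omega'$. So the duration is bounded, and the points $\gamma_y(0)$ along the chain stay in a ball whose cardinality $q$ does not depend on $m$. Put $f_x(p)=\max(0,1-j/m)$, where $j$ is the least number of steps from $x$ to an object $y$ with $\gamma_y(0)=p$.

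Let $d'(x,y)$ be the least length of a directed chain in this half with steps of length at most $L$. Replace the morphism complexes in filtration $\ell<d'(x,y)$ by zero. This changes nothing up to filtration $L$. If $d'(x,y)\le L'$, then at most $2L'/L+1$ steps are needed, so $\|f_x-f_y\|_\infty\le(2L'/L+1)/m$. For $m$ and then $i$ large, Lemma~\ref{anchor} and Theorem~\ref{cost}~(iii) bound the cost by $qc_r/L'+c_r/L$. Let $L'\to\infty$.
\end{proof}

\section{Predictable functions}\label{sec:predict}

Choose $u\in[0,1)$ uniformly, and then independent uniform times $\sigma_j\in[j+u,j+u+1)$ for $j\in\IZ$. The \emph{observation} $\hat\gamma$ of a path $\gamma$ consists of $u$, the $\sigma_j$ and the $\gamma(\sigma_j)$. Its law is equivariant for $Q$ and for the flow.

For an ergodic invariant probability measure $\mu$ on $Y$, the subadditive ergodic theorem shows that $o_T$ converges almost surely to a constant. We call $\mu$ \emph{transient} if this constant is zero. The main result of this section is

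\begin{theorem}\label{predict}
Let $\mu$ be transient and $\delta>0$. Then there are $f\in L^2(Y,\mu)$ of variance one and a $Q$-invariant function $g$ with $\IE|f(\gamma)-g(\hat\gamma)|^2\le\delta^2$.
\end{theorem}

For the rest of the section suppose that this fails. Then $\operatorname{Var}f\le A\,\IE|f-g|^2$ for a constant $A$ and all $f,g$. Apply this to indicator functions of superlevel sets, integrate over the level, and sum over coordinates. For invariant $\ell^1$-valued functions and independent $\gamma,\gamma'$ we get
\begin{equation}\label{gap}
\IE\|f(\gamma)-f(\gamma')\|_1\le2A\,\IE\|f(\gamma)-g(\hat\gamma)\|_1.
\end{equation}

\subsection{Predictable labels}

\begin{lemma}\label{labels}
For every $\eta>0$ there are $b,\varepsilon>0$ with the following property. Let $s\in\IR$, and call $(p,p')$ \emph{near} $\gamma$ if $d_V(p,\gamma(0))\le b$ and $d_V(p',\gamma(s))\le b$. Let a $Q$-invariant label with countably many values be attached to the triples $(\gamma,p,p')$. Suppose that an invariant rule recovers the labels of all near pairs from $\hat\gamma$ with probability at least $1-\varepsilon$. Then there is a path $\gamma'$ such that, with probability at least $1-\eta$, some pair near $\gamma$ has the same label as some pair near $\gamma'$.
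\end{lemma}
\begin{proof}
Let $e^\beta$ exceed the valence of the graph. Put $D_\gamma(p)=\frac1n\int_0^nd_V(p,\gamma(t))dt$, and let $\nu_\gamma$ be the probability measure on $V$ proportional to $e^{-\beta D_\gamma}$. Define $\hat D$ and $\hat\nu$ in the same way from the step function with value $\gamma(\sigma_j)$ on the $j$-th cell. Given $\gamma$ and $u$, the difference $\hat D(p)-D_\gamma(p)$ is a sum of $O(n)$ independent terms of size $O(1/n)$, all but two of mean zero. Hence
\[
\IE\|\hat\nu-\nu_\gamma\|_1\le2\sum_p\nu_\gamma(p)\,\IE\bigl|e^{-\beta(\hat D(p)-D_\gamma(p))}-1\bigr|=O(n^{-1/2}).
\]
Choose $n$ so that this is at most $\varepsilon$. Then choose $b$ so that every $\nu_\gamma$ has mass at least $1-\varepsilon$ within distance $b$ of $\gamma(0)$.

Let $f(\gamma)$ be the distribution of the label under $\nu_\gamma\otimes\nu_{\Phi_s\gamma}$. It can be estimated from $\hat\gamma$ with mean $\ell^1$-error $O(\varepsilon)$. If $\gamma$ and $\gamma'$ share no label on near pairs, then $\|f(\gamma)-f(\gamma')\|_1\ge1$. By~\eqref{gap} this has probability $O(A\varepsilon)$. Take $\varepsilon$ small and apply Fubini's theorem.
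\end{proof}

Let $\tilde\mu$ be the $U$-invariant lift of $\mu$ to the paths with $\gamma(0)=x_0$. Its $Q$-translates define a measure class on $\widetilde Y$ which is invariant under $Q\times\IR$. An event is \emph{predictable} if it is almost surely determined by $\hat\gamma$. A sequence of real functions $f_n$ is \emph{predictable} if $f_n(\gamma)-g_n(\hat\gamma)\to0$ in probability for some $g_n$, where all $f_n$ and $g_n$ are invariant under one open subgroup.

\begin{lemma}\label{factor}
There are a closed subgroup $H\subseteq Q$ and a $Q$-equivariant, flow invariant, measurable map $\zeta\colon\widetilde Y\to Q/H$, almost surely determined by $\hat\gamma$, with the following property. On the fiber $\zeta^{-1}(eH)$, with $H$ in place of $Q$, every predictable sequence satisfies $f_n-c_n\to0$ in probability for suitable constants $c_n$.
\end{lemma}

Here we use that an action with a factor $Q/H$ is induced from the fiber, see~\cite{Zimmer}. The fiber carries an $H\times\IR$-invariant measure class, and its quotient by $H$ is $(Y,\mu)$.

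\begin{proof}
We claim that every predictable sequence of events $E_n$ has a subsequence converging in probability. Otherwise, after translating and passing to a subsequence, the $E_n$ have mutual $\tilde\mu$-distance more than some $\eta>0$. Take $b$ from Lemma~\ref{labels}. For fixed $m$ let $f_n$ be the tuple of indicator functions of $E_{n+1},\dots,E_{n+m}$. Label $(\gamma,p,p')$ by the set
\[
\{f_n(g^{-1}\gamma)\mid d_V(gx_0,p)\le b\}.
\]
Its size is bounded independently of $m$ and $n$, and it contains $f_n(\gamma)$ for near pairs. For large $n$ Lemma~\ref{labels} applies with $s=0$. So $f_n$ takes at most $q$ values on a set of $\tilde\mu$-measure at least $1-\eta$, with $q$ independent of $m$. For $m>2^q$ two of the events agree on this set, a contradiction.

In particular, for $K$ compact open, the algebra of predictable $K$-invariant events is compact and hence atomic. If $K'$ is open and normal in $K$, then $K$ permutes the $K'$-atoms in a $K$-atom transitively. So $Q$ acts on the inverse limit $Z$ of the sets of atoms, and each $K$-atom is one $K$-orbit in $Z$. The flow permutes the $K$-atoms and acts continuously on the measure algebra. As $\IR$ is connected, it fixes each of them. Ergodicity now shows that $Z$ is a single orbit $Q/H$. This defines $\zeta$.

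Functions on the fiber invariant under $K\cap H$ are the same as $K$-invariant functions on the atom $\zeta^{-1}(KH)$. Suppose that a predictable sequence on this atom is not asymptotically constant. Along a subsequence, both $f_n\le c_n$ and $f_n\ge c_n+\eta$ then have probability at least $\eta$, for some $c_n$ and $\eta>0$. Averaging over thresholds in $[c_n,c_n+\eta]$, we find a predictable sequence of superlevel sets. By the claim it has a limit point, which splits the atom. This is impossible.
\end{proof}

From now on we work on the fiber, with a probability measure in its class which projects to $\mu$. Put $K=H\cap U$ and identify $H/K$ with $Hx_0$. Let $y_s$ be uniformly distributed among the points of $Hx_0$ closest to $\gamma(s)$. The law of $d_V(\gamma(s),y_s)$ does not depend on $s$.

\begin{lemma}\label{tight}
There are $a_s\in H$ for $s\ge0$, depending only on $\lfloor s\rfloor$, such that for every $\eta>0$ some compact set $C\subseteq H$ satisfies, for all $s$,
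\[
\IP(y_s\in Ca_sCx_0)\ge1-\eta\quad\text{and}\quad a_{s+1}\in Ca_sC.
\]
\end{lemma}
\begin{proof}
Label $(\gamma,p,p')$ by the $H$-orbit of $g^{-1}(p,p')$, where $\zeta(\gamma)=gH$. By Lemma~\ref{labels} there is an event of probability at least $1-\eta/2$ on which any two pairs $(\gamma(0),\gamma(s))$ agree up to the action of $H$ and an error bounded independently of $s$. Outside a further event of probability $\eta/2$, the pair $(\gamma(0),\gamma(s))$ is boundedly close to $(x_0,y_s)$. So any two of the remaining values $ax_0$, $a'x_0$ of $y_s$ satisfy $a'\in CaC$, with $C$ depending only on $\eta$.

For integral $s$ let $a_sx_0$ be such a value for $\eta=1/10$. The events for small $\eta$ and for times at distance at most one intersect, and the distances between the corresponding points $y_s$ are uniformly bounded in probability. So the same $a_s$ work for every $\eta$ after enlarging $C$, and $a_{s+1}\in Ca_sC$.
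\end{proof}

\subsection{Proof of Theorem~\ref{predict}}

Let $\psi_{n,s}$ be functions on $H/K$, all invariant under one open subgroup, and put $S_n(\gamma)=\frac1n\int_0^n\IE[\psi_{n,s}(y_s)\mid\gamma]\,ds$. Replacing the integral by the sum over the $\sigma_j\in[0,n]$ gives an unbiased estimate of $S_n$. Its mean square error is at most $\frac1n\sup_s\IE\,\psi_{n,s}(y_s)^2$. So Lemma~\ref{factor} shows:
\begin{equation}\label{rigid}
\text{if }\sup_{s\le n}\IE\,\psi_{n,s}(y_s)^2=o(n),\text{ then }S_n-c_n\to0\text{ in probability.}
\end{equation}
The same constants work for every translate of $S_n$ under $H\times\IR$, and the statement also holds along subsequences.

Let $C_0\ni a_0$ be a compact, symmetric, $K$-biinvariant set containing $K$ which satisfies Lemma~\ref{tight} for $\eta=1/100$. Let $H_0$ be the group it generates, and $\Gamma$ the connected locally finite graph on $H_0/K$ defined by $C_0$. Write $|y|$ for the distance from $x_0$ in $\Gamma$, with $|y|=\infty$ outside $\Gamma$. Put $m(s)=\max_{s'\le s}|a_{s'}x_0|$. If $m$ were bounded, then $\gamma(s)$ would lie in a fixed finite set with probability at least $1/2$ for all $s$, contradicting transience. So $\Gamma$ is infinite.

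\emph{Step 1: $m(n)=O(\sqrt n)$.} Otherwise pass to a subsequence with $m(n)/\sqrt n\to\infty$. Let $\chi$ be truncation to $[-4,4]$ and $\psi_{n,s}(y)=\frac n{m(n)}\chi(|y|-m(s))$. Then~\eqref{rigid} gives $S_n\circ\Phi_1-S_n\to0$ in probability. If $m(s)>m(s-1)$ and $y\in C_0a_sC_0x_0$, then $|y|-m(s)$ and $|y|-m(s-1)$ both lie in $[-4,4]$. Since $\chi$ is monotone,
\[
S_n\circ\Phi_1-S_n\ge\frac1{m(n)}\Bigl(\int_1^n\bigl(m(s)-m(s-1)\bigr)\,\IP(y_s\in C_0a_sC_0x_0\mid\gamma)\,ds-8\Bigr).
\]
The right side is at most $1$ and has mean at least $0.99-o(1)$, a contradiction.

\emph{Step 2: $H$ is unimodular.} Let $\Delta$ be the logarithm of the modular function and suppose $\Delta(h)>0$. By Lemma~\ref{tight}, $\Delta(y_s)-\Delta(a_s)$ is uniformly bounded in probability. Let $\psi_{n,s}(y)$ be the truncation of $\Delta(y)-\Delta(a_s)$ to a large fixed interval. Then $S_n(h\gamma)-S_n(\gamma)$ is bounded and has mean at least $\Delta(h)/2$. This contradicts~\eqref{rigid}.

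Hence the mass transport principle~\cite{BLPS} holds on $\Gamma$: an $H_0$-invariant function $F$ of pairs at bounded distance satisfies $\sum_yF(x,y)=\sum_yF(y,x)$.

\emph{Step 3: Construction of flows.} For $s\le n$ put $D_s=C_0a_s^{-1}C_0x_0$. Its diameter is less than $l=2m(n)+5$. Let each vertex of $D_s$ send unit mass, equally divided, along the geodesics of length $l$ starting at it. If all vertices of $\Gamma$ did so, each vertex would carry mass one after each step, by mass transport. So we get a $K$-invariant, finitely supported, antisymmetric function $\theta_s$ on oriented edges with $|\theta_s|\le l$. Its divergence is $1$ on $D_s$ and lies in $[-1,0]$ elsewhere.

It induces the flow $|Ke|\,\theta_s(e)$ on the quotient graph $K\backslash\Gamma$. Cancel directed cycles there. This keeps the divergence and does not increase $|\theta_s|$. In an acyclic flow no edge carries more than the total source, so we now also have
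\[
|\theta_s(e)|\le|D_s|/|Ke|.
\]
For compact $C$ and $g\in Ca_s^{-1}C$, the indices $|Kgx_0|=[K:K\cap gKg^{-1}]$ and the number $|D_s|$ agree up to factors depending only on $C$. Hence $|\theta_s|\le B(C)$ on edges starting in $Ca_s^{-1}Cx_0$, independently of $s$ and $n$.

\emph{Step 4: The contradiction.} For an oriented edge $e$ of $\Gamma$ put $\psi^e_{n,s}(hx_0)=\theta_s(h^{-1}e)$ for $h\in H_0$, and $0$ outside $\Gamma$. By Lemma~\ref{tight} and Step~3, for every $\eta$ there is $B$ with $\IE\,\psi^e_{n,s}(y_s)^2\le B^2+\eta l^2$. By Step~1 the hypothesis of~\eqref{rigid} holds. We have $S_n^{he}(h\gamma)=S_n^e(\gamma)$, and $S_n^e$ is antisymmetric in $e$. So $S_n^e-c_n(e)\to0$ in probability, where $c_n$ can be taken $H_0$-invariant and antisymmetric.

By mass transport, $c_n$ has divergence zero. Hence the sum of the $S_n^e$ over the edges starting at $x_0$ tends to zero in probability. But this sum is an average of the values $\operatorname{div}\theta_s(h^{-1}x_0)$ with $hx_0=y_s$. It lies in $[-1,1]$ and has mean at least $0.98$. This finishes the proof of Theorem~\ref{predict}. \qed

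\section{The construction of clocks}\label{sec:random}

\begin{theorem}\label{zero}
We have $\cost Y=0$.
\end{theorem}

Fix a small $\eta>0$. In this section $C$ denotes constants depending only on $V$, $\kappa$ and $r$. By Lemma~\ref{recurrent} choose $T_j\ge j$ with $\cost\{o_{T_j}\ge1/j\}\le2^{-j}\eta$. Put
\[
Y_0=\{\gamma\in Y\mid o_{T_j}(\gamma)\le1/j\text{ for all }j\ge1\}.
\]
Every compact subset of $Y\setminus Y_0$ has cost at most $\eta$. An ergodic measure which is not transient vanishes on $Y_0$. We will choose $\delta\le\eta$ small in terms of $\eta$, then a function $v$, and finally $L$ large. The symbol $o(1)$ refers to $L\to\infty$, uniformly in $\gamma$.

\subsection{A signal of small entropy}

For $v\colon Y\to\IR^{M+1}$ put $v_\gamma(t)=v(\Phi_t\gamma)$ and $E_j(\gamma)=\int_{-jL}^{jL}|v_\gamma|^2$.

\begin{lemma}\label{signal}
There is a continuous $v\colon Y\to\IR^{M+1}$ which vanishes identically on no orbit through $Y_0$ and has the following properties for large $L$. To each $\gamma\in Y$ is attached a uniformly bounded random function $x\colon\IR\to\IR^{M+1}$, determined by $\gamma$ and a random seed whose law does not depend on $\gamma$, such that:
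\begin{enumerate}[(a)]
\item The law of $x$ is flow equivariant. On bounded intervals it depends continuously on $\gamma$ in total variation;
\item For a fixed seed, $x|_{[-10L,10L]}$ takes at most $e^{CL}$ values as $\gamma$ varies;
\item $\IE\int_{-10L}^{10L}|x-v_\gamma|^2\le C\delta^2E_{12}(\gamma)+o(1)$;
\item For each fixed smooth $\phi$ with $|\phi|\le1$ and support in $[-3,3]$, we have
\[
L^{-1}\Bigl|\int\phi(t/L)v_\gamma(t)dt\Bigr|^2\le C\delta^2E_{12}(\gamma)+o(1).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Consider triples $(f,\tau,g)$, where $f$ is continuous on $Y$, $\tau\in\IR$, and $g$ is a bounded invariant function of the part of $\hat\gamma$ in a bounded time interval. They give continuous functions
\[
F=f\circ\Phi_\tau-f,\qquad n(\gamma)=\IE|F(\gamma)-g(\hat\gamma)|^2,\qquad h=F^2-\delta^{-2}n
\]
on $Y$. If $\mu$ is ergodic and $f$ has variance one, then $\|f\circ\Phi_\tau-f\|_2\ge1$ for some $\tau$. So Theorem~\ref{predict}, scaling and approximation give a sequence of triples, indexed by $i\ge1$, such that every transient $\mu$ has $\int h_i\,d\mu>2$ for some $i$.

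Put $w_0=\delta^{-1}$, $w_i=2^i\delta^{-1}(1+|\tau_i|)(1+\|f_i\|_\infty)$ and $k_i(t)=e^{-|t|/w_i}/2w_i$. Convolutions are taken along the flow. For $i\ge1$ let $\chi_i$ be the truncation of $k_i*h_i-1$ to $[0,1]$. Let $Y_1$ be the compact set of points in $Y_0$ on whose orbits all these $\chi_i$ vanish. Every ergodic measure, and hence every invariant measure, vanishes on $Y_1$. By compactness of the set of invariant measures, there is a continuous $\chi_0\colon Y\to[0,1]$, equal to $1$ on $Y_1$, with the following property. On every long orbit segment, the times within $w_0\log\delta^{-2}$ of a visit to its support have density at most $\delta^2$.

Put $F_0=g_0=1$, $n_0=0$ and $\lambda_i=(k_i*\chi_i)^{1/2}$. Along an orbit, either $\lambda_i$ is zero or $\log\lambda_i$ is $1/2w_i$-Lipschitz. On each orbit through $Y_0$ some $\lambda_iF_i$ is not identically zero. By compactness the indices $i\le M$ suffice for some $M$. Put $v=(\lambda_iF_i)_{i\le M}$.

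Where $\chi_i\ne0$ we have $k_i*(1+\delta^{-2}n_i)\le k_i*F_i^2$. Since $k_i$ is symmetric and has exponential tails, integration along an orbit gives
\begin{equation}\label{weights}
\int_{-10L}^{10L}\lambda_i^2(1+\delta^{-2}n_i)\le\int_{-11L}^{11L}\chi_i\cdot(k_i*F_i^2)+o(1)\le\int_{-12L}^{12L}\lambda_i^2F_i^2+o(1).
\end{equation}

Take a uniformly shifted grid of mesh $\delta w_i$ and a uniform $\vartheta_i\in[0,1)$. On each cell, round the value of $\lambda_i$ at the left endpoint down to a number $e^{\delta(j+\vartheta_i)}$ with $j\in\IZ$, and replace it by $0$ if $j<-L$ or $\lambda_i=0$. Call the result $\hat\lambda_i(t)$, and put $x_i(t)=\hat\lambda_i(t)\,g_i(\Phi_t\hat\gamma)$. The seed consists of the grids, the $\vartheta_i$, and the times $u,\sigma_j$.

On a bounded interval, nearby paths give the same samples and roundings for most seeds. This proves~(a). There are at most $e^{CL}$ orbits of relevant sample sequences. The function $\hat\lambda_i$ has at most $L+2$ initial values, and at most three choices on each of at most $20\cdot2^{-i}L+2$ cells. This proves~(b). Assertion~(c) follows from~\eqref{weights} and $|\hat\lambda_i-\lambda_i|\le C\delta\lambda_i+Ce^{-\delta L}$.

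For~(d) and $i\ge1$, move the difference operator from $f_i$ to $\phi(t/L)\lambda_i$. For large $L$ this bounds the $i$-th coordinate of the integral by $C2^{-i}\delta\int_{-10L}^{10L}\lambda_i$. Now use Cauchy-Schwarz and~\eqref{weights}. For $i=0$, split the integral into the set of density at most $\delta^2$ above and its complement. The integral of $\lambda_0^2$ over the complement is at most $\delta^2\int_{-11L}^{11L}\chi_0+o(1)$. Cauchy-Schwarz on both parts and~\eqref{weights} give the claim.
\end{proof}

There is $e_0>0$ such that for large $L$ we have $E_1>e_0$ on $\Phi_{[-L/4,L/4]}Y_0$. Put
\[
\Omega_0=\{E_1>e_0,\ E_{12}>100E_1\},\qquad Y_2=\{E_1\ge e_0,\ E_{12}\le100E_1\}.
\]
For $\gamma\in\Omega_0$ there is $|t|\le11L$ with $E_1(\Phi_t\gamma)>8E_1(\gamma)$. As $E_1$ is bounded, orbit segments in $\Omega_0$ have bounded duration. So a constant map is a clock on $\Omega_0$.

\subsection{Two random clocks}

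Fix a smooth $\phi\colon\IR\to[0,1]$ with support in $[-3,3]$ which is $1$ on $[-2,2]$. For $j=(n,i)\in\IZ\times\{0,\dots,M\}$ put
\[
a_j^x(t)=L^{-1/2}\int\phi(s/L-t)\,x_i(s)\,e^{-\pi\sqrt{-1}\,ns/10L}\,ds,\qquad b_j^x(t)=|a_j^x(t)|.
\]
Shifting $x$ by $tL$ replaces $a_j^x(0)$ by $e^{\pi\sqrt{-1}\,nt/10}a_j^x(t)$. By Parseval's identity, for $|t|\le7$ the $\ell^2$-norms of $a^x(t)$ and $\partial_ta^x(t)$ are at most $C\|x\|$, where $\|x\|$ is the norm in $L^2[-10L,10L]$. We restrict $j$ to a finite set, chosen by compactness so that $\|a^{v_\gamma}(0)\|_2^2\ge E_1(\gamma)$ on $Y_2$.

Let $\gamma\in Y_2$. Call $x$ \emph{close} to $\gamma$ if $\|x-v_\gamma\|^2\le\delta E_1(\gamma)$. By~(c) the random function attached to $\gamma$ is close with probability at least $1-C\delta$. Call $\gamma$ \emph{steady} if
\[
\|b^{v_\gamma}(t)-b^{v_\gamma}(0)\|_2^2\le\eta^2E_1(\gamma)\quad\text{for }|t|\le1,
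\]
and \emph{moving} otherwise.

\begin{lemma}\label{tests}
Let $\delta$ be small enough. For each of the two types there is a random parameter $\xi$, which determines an open set $\Omega_\xi$ with a clock and a set of \emph{good} pairs $(x,x')$, such that:
\begin{enumerate}[(i)]
\item If $x,x'$ are close to some $\gamma$ of this type, then $(x,x')$ is good with $\xi$-probability at least $1-C\sqrt\eta$;
\item Fix $\xi$, $x'$ and $\gamma$. If the random function $x$ attached to $\gamma$ forms a good pair with $x'$ with probability at least $0.9$, then $\Phi_{[-L/2,L/2]}\gamma\subseteq\Omega_\xi$.
\end{enumerate}
Goodness depends only on the restrictions to $[-10L,10L]$.
\end{lemma}
\begin{proof}
Goodness will be invariant under scaling, so in~(i) we normalize $E_1(\gamma)=1$. We use the inequality $\sup|f|^2\le C\|f\|_2(\|f\|_2+\|f'\|_2)$ on a fixed interval.

\emph{The steady type.} Let the $\xi_j$ be independent standard exponential variables. The \emph{leader} of $x$ at $t$ is the unique maximizer of $b_j^x(t)^2/\xi_j$, if there is one with positive value. Let $Z_j^x(t)$ be $e^{\pi\sqrt{-1}\,nt/10}a_j^x(t)/b_j^x(t)$ if $j$ is the leader, and $0$ otherwise. By~(a), $Z_j(\gamma)=\IE Z_j^x(0)$ is continuous, and $\sum_j|Z_j|\le1$. On the open set where some $|Z_j|$ exceeds $1/2$, let $2\pi z$ be the argument of that $Z_j$. Let $\Omega_\xi$ consist of the $\gamma$ for which $z$ is defined on $\Phi_{[0,L/2]}\gamma$ and has increment of absolute value more than $1$ there. The sign of this increment is constant along an orbit segment in $\Omega_\xi$. So $z$ is a clock.

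Call $(x,x')$ good if one index $j$ leads both functions for all $|t|\le1$, we have $|Z_j^x-Z_j^{x'}|\le1/10$ there, and $Z_j^{x'}$ makes at least two turns on each subinterval of length $1/2$. In~(ii) we get $|Z_j(\Phi_{tL}\gamma)-Z_j^{x'}(t)|\le0.3$ for $|t|\le1$, which implies the assertion.

For~(i), let $u_j$ and $l_j$ be the largest and smallest values of $(b_j^x)^2$ and $(b_j^{x'})^2$ on $[-1,1]$. Steadiness and the inequality above give $\sum(\sqrt{u_j}-\sqrt{l_j})^2\le C\eta$ and $1/2\le\sum u_j\le C$. Hence $\sum(u_j-l_j)\le C\sqrt\eta$. The disjoint events $\{l_j/\xi_j>u_k/\xi_k\text{ for all }k\ne j\}$ have probability at least $l_j/\sum u_k$, and each forces $j$ to lead throughout. Discard the indices $j=(n,i)$ with one of the properties
\[
\sup|a_j^x-a_j^{x'}|^2>l_j/400,\qquad\int_{-1}^1|\partial_ta_j^{x'}|>\sqrt{l_j}/\eta,\qquad|n|\le100/\eta.
\]
The corresponding sums of the $l_j$ are at most $C\delta$, $C\eta^2$ and, by~(d), $C(\delta+\delta^2/\eta)$. For a remaining index with $l_j>0$, the argument of $a_j^{x'}$ varies by at most $1/\eta$, while the exponential factor turns by more than $15/\eta$ on an interval of length $1/2$. So the pair is good on the event belonging to $j$.

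\emph{The moving type.} The curves $b^x$ in~(i) are $C$-Lipschitz. Hence there are a smooth mollifier $\psi$ with support in $[-1,1]$ and a finite set $T\subseteq[-2,2]$, depending only on $\eta$, such that for small $\delta$
\[
\max_{\tau\in T}\|(\psi*b^{x'})'(t+\tau)\|_2\ge\eta/4\quad\text{for }|t|\le1.
\]
Let the $\xi_{j,\tau}$ be independent standard Gaussian variables. Put $g^x(t)=\sum_{j,\tau}\xi_{j,\tau}b_j^x(t+\tau)$ and $h=(\psi*g^{x'})'$. Call $(x,x')$ good if
\[
(\|\psi'\|_1+\|\psi''\|_1)\sup_{|t|\le2}|g^x-g^{x'}|<\min_{|t|\le1}(|h|+|h'|).
\]
The variables $h(t)$ have standard deviation at least $\eta/4$, and $\IE\|h\|_{C^2}$ is bounded in terms of $\eta$. Suppose $\|h\|_{C^2}\le B$ and that the minimum is at most $\varepsilon\le1$. Then $|h|\le(B+2)\varepsilon$ on an interval of length $\sqrt\varepsilon$. But the expected measure of the set of such times is $O((B+2)\varepsilon/\eta)$. So for some $\varepsilon$ depending only on $\eta$, the minimum exceeds $\varepsilon$ with probability at least $1-\eta$. On the other hand, $g^x-g^{x'}$ has mean square $L^2$-norm at most $C|T|\delta$, and its derivative at most $C|T|$. So the left side tends to zero in probability as $\delta\to0$, uniformly in the pair. This proves~(i).

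Let $\bar g(\gamma)$ be the average of the $\alpha$-quantiles of $g^x(0)$ over $\alpha\in[1/3,2/3]$. It is continuous by~(a). Put $g(\gamma)=\int\psi(t)\bar g(\Phi_{-tL}\gamma)dt$, and let primes denote derivatives along $t\mapsto\Phi_{tL}$. Let $\Omega_\xi=\{(g',g'')\ne0\}$ and $2\pi z=\arg(g''+\sqrt{-1}\,g')$. At each zero of $g'$ the map $z$ turns in the same direction. So bounded oscillation bounds the number of these zeros, and hence the total variation of the bounded function $g$. In a compact subset of $\Omega_\xi$, each unit of time contributes a definite amount to this variation. Thus $z$ is a clock.

In~(ii) put $B=\|\psi'\|_1+\|\psi''\|_1$. There is $c<B^{-1}\min(|h|+|h'|)$ such that $\sup|g^x-g^{x'}|\le c$ with probability more than $2/3$. Then $|\bar g(\Phi_{tL}\gamma)-g^{x'}(t)|\le c$ for $|t|\le2$. Therefore $(g',g'')\ne0$ on $\Phi_{[-L,L]}\gamma$.
\end{proof}

\subsection{Proof of Theorem~\ref{zero}}

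For each type choose $I$ independent parameters $\xi$. Fix two seeds. By~(b) they give at most $e^{2CL}$ pairs $(x,x')$ on $[-10L,10L]$. A pair as in Lemma~\ref{tests}~(i) fails to be good for more than $I/100$ of the parameters with probability at most $2^I(C\sqrt\eta)^{I/100}$. For small $\eta$ and large $L$ we can therefore take
\[
I\le CL/\log(1/\eta)
\]
such that, with probability at least $0.99$, every such pair is good for at least $99\%$ of the parameters. By Fubini's theorem we can fix the parameters so that this holds for a set of pairs of seeds of measure at least $0.99$.

Let $\gamma\in Y_2$, and let $x,x'$ be independent copies of its random function. With probability at least $0.98$ both are close to $\gamma$ and the seeds lie in that set. So for one of the parameters the pair is good with probability at least $0.97$, and the same holds for some fixed $x'$. By Lemma~\ref{tests}~(ii), $\Phi_{[-L/2,L/2]}\gamma$ lies in the corresponding $\Omega_\xi$.

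For $\gamma\in Y_0$ the segment $\Phi_{[-L/4,L/4]}\gamma$ lies in $\Omega_0$ or meets $Y_2$. So $Y_0$ is covered by the $2I+1$ open sets $\{\gamma\mid\Phi_{[-L/4,L/4]}\gamma\subseteq\Omega\}$, where $\Omega$ is $\Omega_0$ or one of the $\Omega_\xi$. Add $Y\setminus Y_0$ and shrink to a closed cover of $Y$. Lemma~\ref{clock} gives
\[
\cost Y\le\eta+12(2I+1)c_r/L\le\eta+C/\log(1/\eta)
\]
for large $L$. Let $\eta\to0$. \qed

\section{The assembly map in algebraic $K$-theory}

Theorem~\ref{main} follows from Lemma~\ref{transfer} and Theorem~\ref{zero}.

\begin{proof}[Proof of Corollary~\ref{cor}]
By~\cite[Section~7]{BL}, the Hecke algebra over a compact open subgroup of $Q$ is a directed union of regular rings. So $K$ and $\KH$ agree on it~\cite{WeibelKH}, and the two assembly maps have the same source. By Theorem~\ref{main}, the composite of~\eqref{ass} with $K_n\to\KH_n$ is bijective. This gives~(iii) and a splitting of spectra, whose complementary summand is the fiber of $K\to\KH$.

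Up to a shift, this fiber is the realization of a simplicial spectrum whose homotopy groups in each simplicial degree are sums of $N\!K$-groups of polynomial rings over the Hecke algebra. The $N\!K$-groups of a $\IQ$-algebra are $\IQ$-vector spaces~\cite{WeibelNK}. Hence the fiber is rational, which gives~(i) and~(ii).
\end{proof}

\begin{remark}
Homotopy invariance enters only in Theorem~\ref{cost}~(iv), and that step has no analogue for $K$-theory with arbitrary coefficients. For $G=\IZ$ the complement of the assembly map is $N\!K_n(R)\oplus N\!K_n(R)$. So a proof of $\Nil_n=0$ has to use the regularity of $R$ at this point, as~\cite{BL} does for covirtually cyclic groups. We do not have such a proof for arbitrary $G$.
\end{remark}

\end{document}
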